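\documentclass{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amssymb,mathtools}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem*{mainres}{Main result}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exm}[thm]{Example}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dee}{\,\mathrm{d}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\ip}[2]{\langle#1,#2\rangle}

\title[Haff's law and sticky dynamics for 1D granular gases]{Transition between Haff's law and sticky particle dynamics for 1D granular gases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

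\begin{abstract}
We study the free cooling of a deterministic gas of point particles on the line whose restitution coefficient satisfies $1-e(g)\asymp\eps g^\gamma$ at impact speed $g$. The initial data are random, and the number of particles tends to infinity at fixed density. For $\gamma>1$, $\gamma\ne2$, we prove that the temperature is comparable to $(1+t)^{-2/3}+(1+\eps t)^{-2/(1+\gamma)}$ at all times, uniformly in $\eps$. Thus Haff's law holds forever if $\gamma>2$, and up to a time of order $\eps^{-3/(2-\gamma)}$ if $1<\gamma<2$. For all $0<\gamma<2$, which includes viscoelastic grains, the gas is asymptotically described by the Lagrangian, or entropy, solution of the pressureless Euler system. The proofs rest on two maximum principles for sequences of collisions, and on an estimate backward in time which shows that fast particles cannot all be stopped.
\end{abstract}

\maketitle

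\section{Introduction}

We consider a gas of inelastic point particles on the line, and ask when its motion at large scales is governed by the pressureless Euler system
\begin{equation}\label{eq:euler}
\partial_t\rho+\partial_x(\rho v)=0,\qquad \partial_t(\rho v)+\partial_x(\rho v^2)=0.
\end{equation}
Smooth solutions of \eqref{eq:euler} break down through concentration of mass, so a rule is needed to continue them. One rule is given by the entropy solutions of \cite{BG,NT}, and another by the Lagrangian solutions of \cite{NS,BGSW}. Carrillo and Galtung \cite{CG} proved that the two agree, also in the presence of forces, and raised the question of which continuation is physical. For \eqref{eq:euler} the common solution describes particles which stick together on contact.

Real grains rebound. Two grains meeting with relative speed $g$ separate with speed $e(g)g$, and the restitution coefficient $e(g)$ tends to one for gentle impacts. We assume
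\begin{equation}\label{eq:law}
1-e(g)\asymp\eps g^\gamma,\qquad\gamma>0.
\end{equation}
Viscoelastic spheres have $\gamma=1/5$, see \cite{BP,SP}. Such a gas becomes more elastic as it cools. Starting from a random homogeneous state, there are two competing predictions for its temperature $E(t)$, the mean square velocity. If the gas stays well mixed, a particle of speed $u$ has about $u$ collisions per unit time, each of which takes a fraction $\eps u^\gamma$ of its energy. This gives \emph{Haff's law} $E(t)\asymp(\eps t)^{-2/(1+\gamma)}$, cf.\ \cite{Haff,SP}. If the gas instead forms sticky clusters, these contain about $t^{2/3}$ particles at time $t$, and $E(t)\asymp t^{-2/3}$, see \cite{CPY,Fra}.

For a constant coefficient $e=1-\eps$, Ben-Naim, Chen, Doolen and Redner \cite{BCDR} proposed that Haff's law holds up to a time of order $\eps^{-3/2}$ and that the gas is sticky afterwards. Shinde, Das and Rajesh \cite{SDR1,SDR2} simulated gases which become elastic at small impact speeds, and found agreement with the sticky gas only during an intermediate range of times.

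The rigorous results closest to ours concern kinetic equations. Haff's law was proved for the spatially homogeneous inelastic Boltzmann equation by Mischler and Mouhot \cite{MM}, and for laws such as \eqref{eq:law} by Alonso and Lods \cite{AL}. In that setting clusters cannot form. Jabin and Rey \cite{JR} derived \eqref{eq:euler} from the one-dimensional inelastic Boltzmann equation in the limit of small Knudsen number. At the particle level, the derivations of pressureless systems in \cite{BG,NS,BGSW,Per} start from perfectly inelastic collisions. We work directly with rebounding particles, with no kinetic limit and no assumption of molecular chaos.

\subsection{Main results}
We take $N$ particles with independent gaps of mean one and independent bounded velocities of mean zero and variance $\sigma^2$, and we let $N\to\infty$ at each fixed time. Set
\begin{equation}\label{eq:mu}
\mu\coloneqq\Ex\max_{y\in\R}\bigl(B(y)-\tfrac12y^2\bigr)=0.99619\ldots,
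\end{equation}
where $B$ is a two-sided Brownian motion. The numerical value is taken from \cite{JLM}.

\begin{mainres}
Almost surely, if $\gamma>1$ and $\gamma\neq2$, then
\[
E(t)\asymp(1+t)^{-2/3}+(1+\eps t)^{-2/(1+\gamma)}\qquad\text{for all }t\ge0,
\]
with constants independent of $\eps$. If $0<\gamma<2$, then $E(t)\sim\frac49\mu\sigma^{4/3}t^{-2/3}$ as $t\to\infty$, and the positions and velocities follow the Lagrangian solution of \eqref{eq:euler} with the same data.
\end{mainres}

Precise statements are given in Theorems \ref{thm:cool} and \ref{thm:sticky}, and the resulting regimes are collected in Table \ref{tab}.

\begin{table}[ht]
\begin{tabular}{l|lll}
Exponent & $E(t)$ for large $t$ & Haff's law holds & Asymptotically sticky\\ \hline
$0<\gamma\le1$ & $\sim\frac49\mu\sigma^{4/3}t^{-2/3}$ & range not determined & yes\\
$1<\gamma<2$ & $\sim\frac49\mu\sigma^{4/3}t^{-2/3}$ & until $t\asymp\eps^{-3/(2-\gamma)}$ & yes\\
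$\gamma=2$ & $\asymp t^{-2/3}$ & the exponents coincide & not determined\\
$\gamma>2$ & $\asymp(\eps t)^{-2/(1+\gamma)}$ & for all times & no
\end{tabular}
\caption{The cooling regimes.}\label{tab}
\end{table}

The threshold has a simple origin. In time $t$, a particle with the speed $u$ predicted by Haff's law passes $L=ut$ others, whose mean initial velocity is of order $L^{-1/2}$. Thermal motion dominates this mean flow when $u^2L$ is large. Since $u^2L=u^{2-\gamma}/\eps$, this remains true as $u\to0$ exactly when $\gamma>2$.

The main contributions are the following.
\begin{itemize}
\item We prove Haff's law, with matching upper and lower bounds, for a deterministic many-particle system in the thermodynamic limit. We know of no earlier result of this kind. The lower bound must hold whatever clustering takes place, and it is the more delicate one.
\item We locate the transition between Haff's law and sticky dynamics, both in the exponent $\gamma$ and, for $1<\gamma<2$, in time.
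\item We show that the solution singled out in \cite{CG} is the physical one for freely cooling viscoelastic grains, although their collisions become elastic in the limit.
\end{itemize}
Equal masses and the ordering of the line are used throughout. We do not treat a constant restitution coefficient, for which the dynamics can end in inelastic collapse \cite{MY1}.

Section \ref{s:part} sets up the particle dynamics. Section \ref{s:max} contains the two maximum principles, and Section \ref{s:pers} the persistence of fast particles. The main theorems are proved in Section \ref{s:cool} and illustrated in Section \ref{s:ex}.

\section{Particle dynamics}\label{s:part}

\subsection{Setup and assumptions}
We consider $N$ particles of unit mass at $x_1\le\dots\le x_N$ with velocities $v_i$, and we call the index $i$ the \emph{rank}. The particles move freely until $x_i=x_{i+1}$ and $g=v_i-v_{i+1}>0$ for some $i$. These two velocities are then replaced by
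\begin{equation}\label{eq:coll}
v_i'=v_{i+1}+\kappa(g),\qquad v_{i+1}'=v_i-\kappa(g),\qquad\kappa(g)\coloneqq\tfrac12(1-e(g))g.
\end{equation}
If several pairs can collide at the same instant, we let one of them collide and repeat. Our results hold for every such choice. Velocities are right-continuous in time, and bounds on velocities include the intermediate values in such a sequence. We make two assumptions.
\begin{enumerate}
\item[(A1)] There are $\gamma>0$, $\eps\in(0,1]$, $\Lambda\ge1$ and $e_0>0$ such that
\[
e(g)\ge e_0\quad\text{and}\quad\eps g^\gamma\le1-e(g)\le\Lambda\eps g^\gamma\qquad\text{for }0<g\le2.
\]
\item[(A2)] The gaps $x_i^0-x_{i-1}^0$, $i\in\Z$, are positive and i.i.d., with mean one and finite moments of all orders, and $x_0^0=0$. The velocities $v_i^0\in[-1,1]$ are i.i.d.\ and independent of the gaps, with mean zero and variance $\sigma^2>0$.
\end{enumerate}
Lattice and Poisson positions are both allowed. The $N$-particle system starts from $(x_i^0,v_i^0)_{i=1}^N$. Since \eqref{eq:coll} produces velocities between the old ones, all speeds remain at most one. The temperature
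\[
E_N(t)\coloneqq\frac1N\sum_{i=1}^Nv_i(t)^2
\]
is nonincreasing. We write $S_k$ for the two-sided random walk with $S_0=0$ and $S_k-S_{k-1}=v_k^0$.

For $t\ge1/\eps$ we introduce the Haff speed, the Haff length and the parameter discussed above,
\begin{equation}\label{eq:scales}
u(t)\coloneqq(\eps t)^{-1/(1+\gamma)},\qquad L(t)\coloneqq tu(t)=\frac1{\eps u(t)^\gamma},\qquad\Rc(t)\coloneqq u(t)^2L(t)=u(t)^3t.
\end{equation}
Then $u\le1\le L$, and $uL\ge1$ if $\gamma\ge1$. Constants $c,C>0$ may depend on $\gamma$, $\Lambda$, $e_0$ and the laws in (A2). They do not depend on $N$ or $t$, nor on $\eps$ unless we say so.

\subsection{Labels and the absence of collapse}
As in \cite{MY2}, we attach \emph{labels} to the particles and exchange them at each collision. Two colliding labels then pass through each other, and the velocity of each moves toward that of the other by the amount $\kappa(g)$. We call $\kappa(g)$ the \emph{kick}. The next lemma bounds repeated crossings, in the spirit of Bony's interaction estimate \cite{Bony}.

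\begin{lem}[Repeated crossings]\label{lem:pair}
Let $g_1,g_2,\dots$ be the impact speeds in a finite or infinite run of successive collisions between two labels $p$ and $q$. Let $\tau_p$ and $\tau_q$ bound the sums of all kicks received by $p$ and $q$ during this run. Then $\sum_ng_n\le g_1+\tau_p+\tau_q$, and the term $g_1$ can be omitted if the run is infinite.
\end{lem}

\begin{proof}
The order of $p$ and $q$ changes only when they collide with each other. Hence the values of $v_p-v_q$ just before these collisions alternate in sign. It follows that $g_n+g_{n+1}$ is at most the sum of the kicks received by $p$ and $q$ from the $n$th collision up to, but not including, the next one. We sum over $n$.
\end{proof}

For a constant coefficient, collapse is known to be absent when $N(1-e)$ is small \cite{BC}. Under (A1) it never occurs.

\begin{prp}[Global dynamics]\label{prp:finite}
The total number of collisions in the $N$-particle system is finite.
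\end{prp}

\begin{proof}
A collision between ranks $k$ and $k+1$ lowers $v_1+\dots+v_k$ by $g-\kappa(g)\ge g/2$, and no other collision changes this sum. The impact speeds are therefore summable. Suppose there are infinitely many collisions. After discarding finitely many, only pairs of labels which collide infinitely often remain, and all impact speeds are below a number $\bar g$ with $N\Lambda\eps\bar g^\gamma<1$. Let $\tau\in(0,\infty)$ be the largest sum of remaining kicks received by one label. By (A1) and Lemma \ref{lem:pair}, $\tau\le\frac12\Lambda\eps\bar g^\gamma\cdot N\cdot2\tau<\tau$, a contradiction.
\end{proof}

\subsection{Partial sums and the Lagrangian solution}
For $0\le k\le N$ we set
\[
X_k(t)=\sum_{i\le k}x_i(t),\qquad M_k(t)=\sum_{i\le k}v_i(t),\qquad Y_k(t)=\sum_{i\le k}(x_i^0+tv_i^0),\qquad\Pi_k=Y_k-X_k.
\]
Collisions pass momentum to the right, so $M_k(t)\le M_k(0)=S_k$. Hence $\Pi_k$ is nonnegative and nondecreasing in time, and $\Pi_0=\Pi_N=0$. Let $|\cdot|$ and $\ip\cdot\cdot$ denote the Euclidean norm and inner product on $\R^N$. Since $\ip xv$ does not jump at collisions, we have the virial identity
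\begin{equation}\label{eq:virial}
|x(T)|^2=|x(t)|^2+2(T-t)\ip{x(t)}{v(t)}+2N\int_t^T(T-\tau)E_N(\tau)\dee\tau,\qquad t\le T.
\end{equation}

Let $s(t)$ be the Euclidean projection of $x^0+tv^0$ onto the cone $\{x_1\le\dots\le x_N\}$. We recall from \cite{NS}, see also \cite{BGSW,CG}, that $s(t)$ is the trajectory of particles which merge on contact. Its empirical measure is the Lagrangian, or entropy, solution of \eqref{eq:euler}. Moreover, the partial sums of $s(t)$ form the lower convex envelope of $k\mapsto Y_k(t)$. Mergers also pass momentum to the right between particles in contact, and increase neither the energy nor the largest speed. So the statements of the previous paragraph hold for $s$ as well. We mark the corresponding quantities by a superscript $s$.

\section{Maximum principles}\label{s:max}

In this section $\gamma>1$. We use only the lower bound on $1-e$ in (A1), and the constants depend only on $\gamma$ and on the parameter $\eta$ below.

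\subsection{Comparison with parabolas}
For the Lagrangian solution, any affine function below $Y_k(T)$ is also below $X^s_k(T)$. For the granular gas we prove the same for parabolas, up to an error of order $L(T)^2$.

\begin{prp}[First maximum principle]\label{prp:max}
Let $T\ge1/\eps$ and $0<\eta\le1$, and let $q$ be a quadratic polynomial with $q''=\eta$. Then
\begin{equation}\label{eq:max}
\max_{0\le k\le N}\bigl(q(k)-X_k(T)\bigr)\le\max_{0\le k\le N}\bigl(q(k)-Y_k(T)\bigr)+C_\eta L(T)^2.
\end{equation}
\end{prp}

\begin{proof}
Write $L=L(T)$, and for $t\le T$ set
\[
w_i(t)=q(i)-q(i-1)-x_i(t)-(T-t)v_i(t),\qquad A_k(t)=q(0)+\sum_{i\le k}w_i(t).
\]
These quantities are constant between collisions, and the two maxima in \eqref{eq:max} are $\max_kA_k(T)$ and $\max_kA_k(0)$. Consider a collision between ranks $i$ and $i+1$ at time $T-\tau$. It changes only $w_i$, $w_{i+1}$ and $A_i$, according to
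\[
w_i'=w_{i+1}-\vartheta,\qquad w_{i+1}'=w_i+\vartheta,\qquad\vartheta\coloneqq\eta+\tau\kappa(g)\ \le\ D\coloneqq\eta+\tau g=w_{i+1}-w_i.
\]
We claim that
\begin{equation}\label{eq:theta}
\vartheta\ge Df(D),\qquad\text{where}\quad f(r)\coloneqq\frac{\eta}{2^{2+\gamma}L}\max\Bigl\{1,\frac rL\Bigr\}^\gamma.
\end{equation}
If $D\le2L$, this follows from $\vartheta\ge\eta$. If $D>2L$, then $Tg\ge\tau g\ge D/2$. Since $\eps g^\gamma=(Tg/L)^\gamma/L$ by \eqref{eq:scales}, we obtain $\vartheta\ge\frac12\tau g\,\eps g^\gamma\ge\frac{D}{4L}(\frac D{2L})^\gamma$, which proves the claim.

Define $\varphi(r)=\int_0^r\dee r'/f(r')$. As $\gamma>1$, we have $\varphi\le C_\eta L^2$. As $f$ is nondecreasing, \eqref{eq:theta} gives
\begin{equation}\label{eq:phi}
\varphi(r)-\varphi(r-\vartheta)\ge D\qquad\text{for }\vartheta<r\le D.
\end{equation}
It now suffices to show that no collision increases $\max_iW_i$, where
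\[
W_i\coloneqq\max\{A_{i-1},A_i\}+\varphi(|w_i|).
\]
Only $W_i$ and $W_{i+1}$ change. If $w_i'\le0$, then $w_i\le w_i'\le0$, and
\[
W_i'=A_{i-1}+\varphi(|w_i'|)\le A_{i-1}+\varphi(|w_i|)=W_i.
\]
If $w_i'>0$, then $r\coloneqq w_{i+1}>\vartheta$, and
\[
W_{i+1}-W_i'=w_i+\vartheta+\varphi(r)-\varphi(r-\vartheta).
\]
This is nonnegative if $w_i\ge0$. If $w_i<0$, then $r<D$ and $-w_i<D$, so it is nonnegative by \eqref{eq:phi}. Thus $W_i'\le\max\{W_i,W_{i+1}\}$ in all cases. Reversing the order of the sequence $(A_k)$ replaces $(w_i,w_{i+1})$ by $(-w_{i+1},-w_i)$ and preserves the form of the collision. Hence the same bound holds for $W_{i+1}'$.
\end{proof}

\subsection{Pointwise bounds}
Where the initial data fluctuate little, every particle slows down to the Haff speed.

\begin{dfn}\label{dfn:reg}
Let $T\ge1/\eps$, $u=u(T)$ and $L=L(T)$. A site $j\in\Z$ is \emph{$T$-regular} if, for all $i\in\Z$,
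\[
|S_i-S_j|\le u\,(L+|i-j|),\qquad|x_i^0-x_j^0-(i-j)|\le\tfrac14(L+|i-j|).
\]
\end{dfn}

\begin{prp}[Displacement and speed]\label{prp:point}
There is $C_1=C_1(\gamma)\ge1$ with the following property. If $j$ is $T$-regular and $2L\le j\le N-2L$, then
\[
|x_j(t)-x_j^0|\le C_1L\quad\text{for }0\le t\le T,\qquad|v_j(t)|\le C_1u\quad\text{for }2^{-1-\gamma}T\le t\le T.
\]
\end{prp}

\begin{proof}
We apply \eqref{eq:max} with $q(k)=(k-j)x_j^0+\frac18(k-j)^2$ and retain $k=j$ on the left. Using regularity and $Tu=L$, we find for $t\le T$ that
\[
\Pi_j(t)\le\Pi_j(T)\le\sup_{n\in\Z}\Bigl(\tfrac18n^2-\tfrac38n^2+CL(L+|n|)\Bigr)+CL^2\le CL^2.
\]
Take $n=\lceil L\rceil$. As the particles are ordered and $\Pi\ge0$,
\[
\frac{Y_j-Y_{j-n}-\Pi_j}{n}\le\frac{X_j-X_{j-n}}{n}\le x_j\le\frac{X_{j+n}-X_j}{n}\le\frac{Y_{j+n}-Y_j+\Pi_j}{n}.
\]
By regularity both outer terms are $x_j^0+O(L)$, which is the first bound.

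For the speed we use a second maximum principle. Fix $\alpha\ge2u$, let $\psi(r)=2r^{1-\gamma}/(\eps(\gamma-1))$, and define
\[
V_k(t)\coloneqq\alpha k-M_{k-1}(t)-\tfrac\alpha4\bigl(x_k(t)-\alpha t\bigr)-\psi\bigl(v_k(t)-\alpha\bigr)\qquad\text{if }v_k(t)>\alpha,
\]
and $V_k(t)=-\infty$ otherwise. No $V_k$ increases in free flight. A collision between ranks $k$ and $k+1$ changes only $V_k$ and $V_{k+1}$, and we claim that both new values are at most the old $V_k$. For $V_k'$ this holds because $v_k'\le v_k$. If $V_{k+1}'$ is finite, then $r\coloneqq v_k-\alpha>\kappa(g)$. Since $v_k'\ge v_k-g$ and $\psi$ is convex,
\[
V_{k+1}'-V_k=\alpha-v_k'-\bigl(\psi(r-\kappa(g))-\psi(r)\bigr)\le g-r-\frac{2\kappa(g)}{\eps r^\gamma}\le g-r-g\Bigl(\frac gr\Bigr)^\gamma.
\]
The right-hand side is nonpositive both for $g\le r$ and for $g>r$. This proves the claim, and shows that $\max_{k\le j}V_k$ is nonincreasing in time.

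Suppose that $v_j(t)\ge4u$, and take $\alpha=v_j(t)/2$. From $V_j(t)\le\max_{i\le j}V_i(0)$, $M_{j-1}(t)\le S_{j-1}$ and $\psi>0$ we get
\[
\frac{\alpha^2t}4\le\frac\alpha4\bigl(x_j(t)-x_j^0\bigr)+\psi(\alpha)+\max_{i\le j}\Bigl(S_{j-1}-S_{i-1}-\alpha(j-i)+\frac\alpha4(x_j^0-x_i^0)\Bigr).
\]
Here $\psi(\alpha)\le\psi(u)=CuL$. As $uL\ge1$, regularity gives $S_{j-1}-S_{i-1}\le u(3L+j-i)$, so the maximum is at most $2\alpha L$. Together with the first bound this yields $\alpha t\le CL=CuT$. Hence $v_j(t)\le Cu$ for $t\ge2^{-1-\gamma}T$. The bound for $-v_j$ follows by reflecting the line.
\end{proof}

\section{Persistence of fast particles}\label{s:pers}

The bounds above do not give a lower bound on the temperature. At the Haff speed, a group of $L$ particles can lose a fixed fraction of its energy in each dyadic time interval, and such losses could accumulate. We rule this out by counting fast particles. Throughout this section $\gamma>1$.

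\subsection{An estimate backward in time}
If few particles in a region are fast at the end of a time step, then the others were already slow at its beginning.

\begin{lem}[Persistence]\label{lem:pers}
Let $t_0<t_1$, $y_0\in\R$ and $0<a\le U$. Assume that for $t_0\le t\le t_1$ all particles within distance $2U(t_1-t_0)$ of $y_0$ have speed at most $U$. Assume that at time $t_1$ the cone
\[
\Cc=\{(t,y)\colon t_0\le t\le t_1,\ |y-y_0|\le U(t-t_0)\}
\]
contains at most $n$ particles, of which at most $m$ have speed above $a$, and that
\begin{equation}\label{eq:small}
\theta\coloneqq\Lambda\eps\bigl(n(4a/e_0)^\gamma+m(2U)^\gamma\bigr)\le\frac a{4U}.
\end{equation}
Then a label which is at $y_0$ with speed above $2a$ at time $t_0$ is in $\Cc$ with speed above $a$ at time $t_1$.
\end{lem}

\begin{proof}
A label in $\Cc$ stays in $\Cc$ until time $t_1$, so at most $n$ labels ever visit $\Cc$. We call such a label \emph{slow} if its speed at time $t_1$ is at most $a$. If the conclusion fails, there is a last collision in $\Cc$ which some slow label $p_0$ enters with speed above $2a$. We consider only this collision and the later ones in $\Cc$. After each of them, the slow labels taking part have speed at most $2a$.

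For a label $p$, let $\tau_p$ be the sum of its kicks in these collisions, and let $\tau=\max_p\tau_p$. Let $\tau_p^*$ be the part of $\tau_p$ which comes from collisions where $g\le4a/e_0$ or the partner is not slow. Lemma \ref{lem:pair} bounds the sum of the impact speeds of each pair by $2U+2\tau$. Therefore (A1) gives
\begin{equation}\label{eq:taustar}
\tau_p^*\le\theta(U+\tau).
\end{equation}

In any other collision of $p$, the partner leaves with speed at most $2a$, while the relative speed afterwards is $e(g)g>4a$. This has two consequences. First, $p$ is not slow, so that $\tau_{p_0}=\tau_{p_0}^*$. Second, the new velocity of $p$ has the same sign as its velocity relative to the partner, so the kick lowers the speed of $p$ by exactly $\kappa(g)$. The speed of $p$ starts below $U$ and increases by at most $\tau_p^*$ in total. It follows that $\tau_p-\tau_p^*\le U+\tau_p^*$.

With \eqref{eq:taustar} this gives $\tau\le U+2\theta(U+\tau)$, and hence $\tau\le3U$ because $\theta\le\frac14$. Then $\tau_{p_0}=\tau_{p_0}^*\le4\theta U\le a$. So $p_0$ entered the first of the collisions with speed at most $2a$, which is a contradiction.
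\end{proof}

\subsection{Counting across scales}
We divide time into steps over which the Haff speed is halved. Let $T_{-1}=0$ and, for $k\ge0$,
\[
T_k=\frac{2^{(1+\gamma)k}}\eps,\qquad u_k=u(T_k)=2^{-k},\qquad L_k=L(T_k)=\frac{2^{\gamma k}}\eps,\qquad\Rc_k=\Rc(T_k)=\frac{2^{(\gamma-2)k}}\eps.
\]

\begin{prp}[A positive fraction is fast]\label{prp:count}
Let $\gamma>1$, $\gamma\ne2$. There is $\Rc_*\ge1$, depending only on $\gamma$ and the laws in (A2), and there are $\delta,c>0$ such that, almost surely,
\[
\liminf_{N\to\infty}\frac1N\#\{i\colon|v_i(T_k)|>\delta u_k\}\ge c\qquad\text{whenever }\min\{\Rc_0,\Rc_k\}\ge\Rc_*.
\]
\end{prp}

\begin{proof}
Let $F_k=\{i\colon|v_i(T_k)|>\delta2^{-k}\}$ for $k\ge-1$, where $\delta\le\sigma/4$ is chosen below. All intervals in this proof are intervals of integers, and $|\cdot|$ denotes cardinality.

\emph{Step 1: a single time step.} Let $k\ge0$ and $\ell_k=\lceil6C_1L_k\rceil$. We call $J=[j-\ell_k,j+\ell_k]$ a \emph{window}, and note that $|J|\le15C_1L_k$. Suppose that all sites of $J$ satisfy the hypotheses of Proposition \ref{prp:point} with $T=T_k$. Then the particles with ranks in $J$ have speed at most $U=C_1u_k$ during $[T_{k-1},T_k]$; for $k=0$ this is trivial. Moreover, the two particles of rank $j\pm\ell_k$ stay farther than $\frac14(3\ell_k-L_k)-C_1L_k>3C_1L_k$ from $x_j^0$. By the ordering, only ranks in $J$ come within distance $2UT_k=2C_1L_k$ of $y_0=x_j(T_{k-1})$.

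We apply Lemma \ref{lem:pers} with $a=\delta u_k$, $n=|J|$ and $m=\lambda L_k$. Since $\eps L_ku_k^\gamma=1$, condition \eqref{eq:small} follows from
\[
\Lambda\bigl(15C_1(4\delta/e_0)^\gamma+\lambda(2C_1)^\gamma\bigr)\le\frac\delta{4C_1}.
\]
As $\gamma>1$, we can achieve this by fixing first $\delta$ and then $\lambda>0$ small. We conclude that
\begin{equation}\label{eq:step}
\begin{gathered}
\text{if }j\in F_{k-1}\text{ and }|F_k\cap J|\le\lambda L_k,\text{ then the label with rank }j\text{ at time }T_{k-1}\\
\text{has its rank in }F_k\cap J\text{ at time }T_k.
\end{gathered}
\end{equation}

\emph{Step 2: bad blocks.} For each $k\ge0$ we partition $\Z$ into blocks of length $b_k=\lceil L_k\rceil$. A block is \emph{bad} if it contains a site which is not $T_k$-regular. For $k=0$ we also call it bad if fewer than $pb_0/2$ of its sites have $|v_i^0|>\sigma/2$, where $p>0$ is the probability of this inequality. Let $B_k$ be the union of the bad blocks of level $k$.

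By the triangle inequality, all sites of a block are regular if its first site satisfies the inequalities of Definition \ref{dfn:reg} with the right-hand sides divided by four. Kolmogorov's maximal inequality, applied on the ranges $|i-j|\le2^{n+1}L_k$, $n\ge0$, shows that this fails with probability at most $C/(u_k^2L_k)$. Chebyshev's inequality handles the extra condition for $k=0$. Hence a block of level $k$ is bad with probability at most $C/\Rc_k$, where $C$ depends only on the laws in (A2).

\emph{Step 3: a bound in every interval.} Let $K=50C_1$, and define
\[
r_k=KL_k,\qquad\nu_k(I)=|I|-(K+1)\sum_{i=0}^k|B_i\cap I|\qquad\text{for }k\ge0,
\]
together with $r_{-1}=KL_0/2$ and $\nu_{-1}(I)=|I|-|B_0\cap I|$. With $\lambda'=\min\{p/2,\lambda/(65C_1)\}$, we claim that
\begin{equation}\label{eq:hall}
|F_k\cap I|\ge\lambda'\bigl(\nu_k(I)-r_k\bigr)\qquad\text{for all }k\ge-1\text{ and all intervals }I\subset[1,N].
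\end{equation}
For $k=-1$ this follows by summing over the good blocks contained in $I$. We proceed by induction on $k$ and, for fixed $k$, on $|I|$. The empty interval is trivial.

Suppose first that $I$ contains a nonempty interval $W$ with
\[
|F_k\cap W|\ge\lambda'\bigl(\nu_k(W)+r_k\bigr).
\]
Adding this inequality to \eqref{eq:hall} for the two intervals which make up $I\setminus W$ gives \eqref{eq:hall} for $I$. A bad block of level $k$ is such an interval $W$, since $\nu_k(W)\le-Kb_k\le-r_k$. So is a window with $|F_k\cap W|>\lambda L_k$, since $\nu_k(W)+r_k\le65C_1L_k$.

Suppose next that $I$ contains no such interval, and let $I'$ be $I$ with $\ell_k+2b_k$ sites removed from each end. The window around any $j\in I'$ lies in $I$, meets no bad block of level $k$, and keeps distance $2L_k$ from the ends of the chain. It contains at most $\lambda L_k$ elements of $F_k$. Thus \eqref{eq:step} applies to every $j\in F_{k-1}\cap I'$. Distinct labels have distinct ranks, so
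\[
|F_k\cap I|\ge|F_{k-1}\cap I'|\ge\lambda'\bigl(\nu_k(I)-2(\ell_k+2b_k)-r_{k-1}\bigr).
\]
Since $2(\ell_k+2b_k)\le22C_1L_k\le r_k-r_{k-1}$, this proves \eqref{eq:hall}.

\emph{Step 4: conclusion.} We take $I=[1,N]$ in \eqref{eq:hall}. By Step 2 and the ergodic theorem, almost surely,
\[
\liminf_{N\to\infty}\frac{|F_k|}N\ge\lambda'\Bigl(1-C(K+1)\sum_{i=0}^k\frac1{\Rc_i}\Bigr).
\]
As $\gamma\ne2$, the sum is geometric and bounded by $C(\gamma)/\min\{\Rc_0,\Rc_k\}$. A suitable choice of $\Rc_*$ makes the right-hand side at least $\lambda'/2$.
\end{proof}

\section{The cooling law}\label{s:cool}

\subsection{The integrated temperature}
The virial identity expresses the quantity
\[
I_N(t)\coloneqq\int_0^t(t-\tau)E_N(\tau)\dee\tau
\]
in terms of positions alone, so it can be estimated by Proposition \ref{prp:max}. For $\beta>0$ let
\[
m_\beta(t)\coloneqq\Ex\sup_{n\in\Z}\bigl(-tS_n-\tfrac\beta2n^2\bigr).
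\]

\begin{lem}\label{lem:I}
We have $m_\beta(t)\sim\beta^{-1/3}\mu(\sigma t)^{4/3}$ as $t\to\infty$. Let $\gamma>1$, $0<\eta\le\frac14$, and assume the lower bound on $1-e$ in (A1). Then, almost surely, for all $t\ge1/\eps$,
\begin{equation}\label{eq:I}
m_{1+\eta}(t)-C_\eta\le\liminf_{N\to\infty}I_N(t)\le\limsup_{N\to\infty}I_N(t)\le m_{1-2\eta}(t)+C_\eta L(t)^2.
\end{equation}
The same holds for $I_N^s$, with $L(t)$ replaced by $1$.
\end{lem}

\begin{proof}
Let $n_0=\lceil Kt^{2/3}\rceil$. By Donsker's theorem, the supremum over $|n|\le n_0$, divided by $t^{4/3}$, converges in law to $\max_{|y|\le K}(\sigma B(y)-\frac\beta2y^2)$. It is bounded in $L^2$ by Doob's inequality, so the expectations converge too. On the ranges $2^in_0<|n|\le2^{i+1}n_0$ we use Doob's inequality and $(a-b)_+\le a^2/(4b)$ to get
\[
\Ex\sup_{|n|>n_0}\bigl(t|S_n|-\tfrac\beta2n^2\bigr)_+\le\frac{Ct^2}{\beta n_0}\le\frac{Ct^{4/3}}{\beta K}.
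\]
Letting $K\to\infty$ and using Brownian scaling gives the first statement.

For the second, define
\[
\Phi(y)\coloneqq\sum_{i=1}^N\bigl(y-x_i(t)\bigr)_+-\sum_{\substack{1\le i\le N\\ x_i^0<y}}\bigl(y-x_i^0-tv_i^0\bigr).
\]
Conservation of momentum and \eqref{eq:virial} give
\begin{equation}\label{eq:Phi}
\int_\R\Phi(y)\dee y=\tfrac12\bigl(|x(t)|^2-|x^0|^2\bigr)-t\ip{x^0}{v^0}=NI_N(t).
\end{equation}
For $y\le x_1^0$ we have $\Phi(y)=\sum_i(y-x_i(t))_+$, and for $y>x_N^0$ we have $\Phi(y)=\sum_i(x_i(t)-y)_+$. Speeds are at most one, so only particles starting within distance $t$ of an end contribute there. These two regions therefore contribute $o(N)$ to \eqref{eq:Phi}, almost surely.

For $x_j^0<y\le x_{j+1}^0$, the ordering of the particles gives
\[
\Phi(y)=\max_k\bigl(ky-X_k(t)\bigr)-\bigl(jy-Y_j(t)\bigr)\ge0.
\]
Let $G_j=1+\sup_n|x_{j+n}^0-x_j^0-n|/(1+|n|)^{2/3}$. It has moments of all orders, by a union bound and the Marcinkiewicz--Zygmund inequality. For $k=j+n$ we have
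\[
(ky-Y_k)-(jy-Y_j)=-t(S_{j+n}-S_j)-Q,
\]
where $Q$ is the sum of $|x_i^0-y|$ over $\min\{j,k\}<i\le\max\{j,k\}$. By Young's inequality,
\[
|Q-\tfrac12n^2|\le CG_j|n|^{5/3}\le\tfrac\eta2n^2+C_\eta G_j^6.
\]
Set $Z_j^\beta=\sup_n\bigl(-t(S_{j+n}-S_j)-\frac\beta2n^2\bigr)$, which is attained at some $|n|\le2t/\beta$. We use $X_k\le Y_k$ for a lower bound, and Proposition \ref{prp:max} with $q(k)=ky+\frac\eta2(k-j)^2$ for an upper bound. This yields
\[
Z_j^{1+\eta}-C_\eta G_j^6\le\Phi(y)\le Z_j^{1-2\eta}+C_\eta\bigl(G_j^6+L(t)^2\bigr),
\]
where the lower bound holds for $2t\le j\le N-2t$. We integrate over each gap, sum over $j$, and apply the ergodic theorem. Since $Z_j^\beta$ is independent of the gaps, which have mean one, we obtain \eqref{eq:I} for rational $t$. It extends to all $t$ because $I_N$ is monotone and the bounds are continuous.

For $s$ the envelope property gives $\max_k(ky-X_k^s)=\max_k(ky-Y_k)$, which replaces Proposition \ref{prp:max}.
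\end{proof}

\subsection{Cooling theorems and proofs}
We can now state our main results. In both, (A1) and (A2) are assumed, and the conclusions hold almost surely.

\begin{thm}[Haff's law and its crossover]\label{thm:cool}
Let $\gamma>1$, $\gamma\ne2$, and
\[
\Theta(t)\coloneqq(1+t)^{-2/3}+(1+\eps t)^{-2/(1+\gamma)}.
\]
There are $c,C>0$, independent of $\eps$, such that for all $t\ge0$
\[
c\,\Theta(t)\le\liminf_{N\to\infty}E_N(t)\le\limsup_{N\to\infty}E_N(t)\le C\,\Theta(t).
\]
For $\gamma=2$ the same holds with $c$ depending on $\eps$.
\end{thm}

\begin{thm}[The sticky regime]\label{thm:sticky}
Let $0<\gamma<2$, and let $\mu$ be given by \eqref{eq:mu}. Then
\begin{equation}\label{eq:const}
\lim_{t\to\infty}\limsup_{N\to\infty}\Bigl|t^{2/3}E_N(t)-\tfrac49\mu\sigma^{4/3}\Bigr|=0,
\end{equation}
and the Lagrangian solution $s$ with the same initial data satisfies
\begin{equation}\label{eq:close}
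\lim_{t\to\infty}\limsup_{N\to\infty}\frac1N\Bigl(t^{-4/3}|x(t)-s(t)|^2+t^{2/3}|v(t)-\dot s(t)|^2\Bigr)=0.
\end{equation}
\end{thm}

The weights in \eqref{eq:close} correspond to the spacing $t^{2/3}$ and the speed $t^{-1/3}$ of sticky clusters. The statement fails above the threshold.

\begin{cor}[Failure of sticky dynamics]\label{cor:fail}
If $\gamma>2$, then, almost surely,
\[
\lim_{t\to\infty}\liminf_{N\to\infty}\frac{t^{2/3}}N|v(t)-\dot s(t)|^2=\infty.
\]
\end{cor}

\begin{proof}[Proof of Theorem \ref{thm:cool}]
For $t\le1/\eps$ the upper bound follows from $E_N\le1$. For $t\ge1/\eps$ we use $t^2E_N(t)\le2I_N(t)$ and Lemma \ref{lem:I} with $\eta=\frac14$, which give $\limsup_NE_N(t)\le C(t^{-2/3}+u(t)^2)$.

We turn to the lower bound. As $E_N$ is nonincreasing, it suffices to prove
\begin{equation}\label{eq:goal}
\liminf_{N\to\infty}E_N(T_k)\ge c\max\{u_k^2,T_k^{-2/3}\}\qquad\text{for all }k\ge0.
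\end{equation}
Note that $u_k^2=\Rc_k^{2/3}T_k^{-2/3}$. If $\min\{\Rc_0,\Rc_k\}\ge\Rc_*$ and $\gamma\ne2$, then \eqref{eq:goal} follows from Proposition \ref{prp:count}.

Suppose next that $\Rc_k\le R$ for some fixed $R\ge1$, and write $t=T_k$. Then $L(2t)^2\le4R^{2/3}t^{4/3}$, so Lemma \ref{lem:I} gives $\limsup_NI_N(2t)\le C_Rt^{4/3}$. The function $I_N$ is convex, with $I_N''=E_N$ nonincreasing and $tI_N'(t)\le I_N(2t)$. For $K\ge2$ it follows that
\[
I_N(Kt)\le(K+1)I_N(2t)+K^2t^2E_N(t).
\]
By Lemma \ref{lem:I}, the lower limit of the left-hand side is at least $c(Kt)^{4/3}$ once $K$ is large. Fixing $K$ large in terms of $R$ gives $\liminf_NE_N(t)\ge c_Rt^{-2/3}$. This is \eqref{eq:goal} with a constant depending on $R$.

If $1<\gamma<2$, then $\Rc_k\le\Rc_0$, and the two cases with $R=\Rc_*$ cover all $k$. If $\gamma=2$, the second case applies with $R=1/\eps$. If $\gamma>2$, then (A1) remains true with $\eps'=\min\{\eps,1/\Rc_*\}$ and $\Lambda\Rc_*$ in place of $\eps$ and $\Lambda$. This does not change $\Rc_*$, and now $\Rc_k\ge\Rc_0\ge\Rc_*$ for all $k$. So the first case gives the lower bound with $\eps'$ in $\Theta$, which implies the one with $\eps$.
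\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sticky}]
Choose $\gamma'\in(1,2)$ with $\gamma'\ge\gamma$. Then $1-e(g)\ge2^{\gamma-\gamma'}\eps g^{\gamma'}$ for $g\le2$, so Lemma \ref{lem:I} applies with exponent $\gamma'$. The corresponding Haff length satisfies $L(t)^2=O(t^{2\gamma'/(1+\gamma')})=o(t^{4/3})$. Letting $\eta\to0$ in \eqref{eq:I}, we obtain
\begin{equation}\label{eq:Iasym}
\lim_{t\to\infty}\limsup_{N\to\infty}\bigl|t^{-4/3}I_N(t)-\mu\sigma^{4/3}\bigr|=0.
\end{equation}
Since $I_N''=E_N$ is nonincreasing, for $0<h<t/2$ we have
\[
I_N(t+2h)-2I_N(t+h)+I_N(t)\le h^2E_N(t)\le I_N(t)-2I_N(t-h)+I_N(t-2h).
\]
We take $h=\omega t$ and let $N\to\infty$, $t\to\infty$ and $\omega\to0$, in this order. This gives \eqref{eq:const}. The same argument proves \eqref{eq:Iasym} and \eqref{eq:const} for $I_N^s$ and $E_N^s$.

To prove \eqref{eq:close}, let
\[
\Delta(t)\coloneqq|x(t)|^2-|s(t)|^2=2N\bigl(I_N(t)-I_N^s(t)\bigr),
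\]
so that $\limsup_N|\Delta(t)|/N=o(t^{4/3})$. Fix $h\ge0$ and $T=t+h$, and consider $z(\tau)=x(\tau)+(T-\tau)v(\tau)$ for $\tau\le T$. It is constant between collisions. Collisions pass momentum to the right and $s(T)$ is ordered, so $\ip{z(\tau)}{s(T)}$ is nondecreasing in $\tau$. Since $s(T)$ is the projection of $z(0)$ onto a cone, $\ip{z(0)}{s(T)}=|s(T)|^2$. Therefore $|z(t)-s(T)|^2\le|z(t)|^2-|s(T)|^2$. On the other hand, \eqref{eq:virial} gives $|z(t)|^2\le|x(T)|^2+Nh^2(E_N(t)-E_N(T))$. Together,
\begin{equation}\label{eq:forecast}
|x(t)+hv(t)-s(t+h)|^2\le\Delta(t+h)+Nh^2\bigl(E_N(t)-E_N(t+h)\bigr).
\end{equation}
With $h=0$ this is the assertion on the positions.

Inequality \eqref{eq:forecast} also holds for $s$ in place of $x$, with $\Delta=0$ and $E_N^s$ in place of $E_N$. Moreover,
\[
h|v(t)-\dot s(t)|\le|x(t)+hv(t)-s(t+h)|+|s(t)+h\dot s(t)-s(t+h)|+|x(t)-s(t)|.
\]
Taking $h=\omega t$ and using \eqref{eq:const} for both gases, we arrive at
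\[
\limsup_{t\to\infty}\limsup_{N\to\infty}\frac{t^{2/3}}N|v(t)-\dot s(t)|^2\le C\bigl(1-(1+\omega)^{-2/3}\bigr).
\]
We conclude by letting $\omega\to0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:fail}]
We have $N^{-1/2}|v-\dot s|\ge E_N^{1/2}-(E_N^s)^{1/2}$. The law \eqref{eq:const} for $E_N^s$ does not involve $\gamma$, while $t^{2/3}\liminf_NE_N(t)\to\infty$ by Theorem \ref{thm:cool}.
\end{proof}

\section{Examples}\label{s:ex}

\begin{exm}[Viscoelastic grains]
Let $e$ satisfy (A1) with $\gamma=1/5$, for instance $e(g)=1/(1+ag^{1/5})$ with $a>0$. Haff's law would give the decay $t^{-5/3}$, cf.\ \cite{SP,AL}. By Theorem \ref{thm:sticky} this cannot persist on the line. The temperature is asymptotic to $\frac49\mu\sigma^{4/3}t^{-2/3}\approx0.443\,\sigma^{4/3}t^{-2/3}$, whatever the value of $a$.
\end{exm}

\begin{exm}[A smooth elastic cutoff]
Laws of the type $e(g)=r+(1-r)\exp(-(g/g_0)^\gamma)$ with $0<r<1$ are used in \cite{SDR1,SDR2}. They satisfy (A1), and the long-time behavior is decided by $\gamma$ rather than by the cutoff speed $g_0$. For $\gamma<2$ the gas is asymptotically sticky in the sense of \eqref{eq:close}, however large $g_0$ is. For $\gamma>2$ it eventually obeys Haff's law, however small $g_0$ is.
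\end{exm}

\begin{exm}[Weak inelasticity]
Let $e(g)=1-\eps g^\gamma$ with $1<\gamma<2$ and $\eps\le1/8$. Theorem \ref{thm:cool} gives three regimes. The temperature is of order one until $t\asymp1/\eps$, follows Haff's law until $t\asymp\eps^{-3/(2-\gamma)}$, and is of order $t^{-2/3}$ afterwards. This is the scenario proposed in \cite{BCDR}, and their crossover time $\eps^{-3/2}$ is what our formula gives at $\gamma=0$.
\end{exm}

\begin{rem}[Remaining cases]
For $\gamma\le1$ our argument identifies the final regime but not the sharp crossover time. For $\gamma=2$ it gives the exponent, but does not decide whether \eqref{eq:close} holds. Finally, \eqref{eq:close} is a mean square statement at the scale of the clusters, and says nothing about their internal structure.
\end{rem}

\end{document}
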